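\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Interacting Quantum Gases in the Continuum:\\
Algebraic Decay and Absence of Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a gas of bosons or fermions in $\R^d$ with a superstable pair
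interaction, for instance of Lennard-Jones or hard-core type, at any inverse
temperature $\beta<\infty$ and any chemical potential. Local particle numbers
and momenta are unbounded, so the McBryan--Spencer bounds for lattice models do
not apply. Our main result is that in two dimensions the one-particle density
matrix decays at least like $|x-y|^{-\eta}$ for every $\eta<1/(4\pi\beta\rho)$,
where $\rho$ is the density. This is the predicted exponent, with the total
density in place of the superfluid one. Cooper pair correlations obey a similar
bound. The same estimates exclude crystalline order in two dimensions (for
potentials smooth off the origin) and jumps of the density in one. In every
dimension they give the large deviation principle for the density without any
smallness assumption.
\end{abstract}

\noindent\emph{Keywords:} Bose and Fermi gases, superstability estimates,
Hohenberg--Mermin--Wagner theorem, decay of correlations, large deviations.

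\noindent\emph{MSC:} Primary 82B10; Secondary 82B21, 82B26, 60F10.

\section{Introduction}

This paper deals with the thermal equilibrium of identical bosons or fermions
moving in $\R^d$. In units $\hbar=2m=1$, the energy of the particles has two
parts:

(i) a one-body part $\sum_i(-\Delta_i-v(x_i))$, where $v$ is the chemical
potential $\mu$, possibly modified near the walls of the container;

(ii) a pair interaction $\sum_{i<j}\Phi(x_i-x_j)$, which may be singular, may
have a hard core, and may have an attractive tail of infinite range.

Helium films and planar atomic gases are the standard examples. Such a gas can
place arbitrarily many particles, with arbitrarily large momenta, in a unit cell.
For this reason some basic theorems on lattice models and on classical gases have
lacked a counterpart for it outside perturbative regimes. We consider three
questions.
\begin{itemize}
\item[(\textbf{D})] \emph{Decay}: for $d=2$, do the reduced density matrices decay
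at least like a power of the distance at every positive temperature?
\item[(\textbf{C})] \emph{Crystals}: for $d\le2$, are the equilibrium states
translation invariant?
\item[(\textbf{F})] \emph{Fluctuations}: are large deviations of the density
governed by the pressure, and is the density continuous in $\mu$ for $d=1$?
\end{itemize}

Our main concern is (D). Hohenberg's argument \cite{Ho}, made rigorous for the
Bose gas in \cite{BM}, excludes a condensate for $d\le2$ but gives no power of
the distance. For a planar superfluid one expects the one-particle density matrix
to decay with exponent $1/(4\pi\beta\rho_s)$, where $\rho_s$ is the superfluid
density \cite{KK,Po}. Power-law upper bounds were found by McBryan and Spencer
\cite{MS} for classical rotators and extended to quantum lattice models in
\cite{KT,BFU}. These proofs bound the cost of a complex gauge transformation by an
operator norm. In the continuum that cost is $\sum_i|\nabla a(x_i)|^2$, which is
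unbounded. To our knowledge, decay has been proved there only at small activity
\cite{Gi} and for repulsive bosons below a small threshold for $\mu$ \cite{SU},
that is, where no superfluid is expected.

We answer (D) for all $\beta$ and $\mu$, with the predicted exponent in which
$\rho_s$ is replaced by the total density (Theorem~\ref{t:decay}). We also answer
(F), and we answer (C) for potentials that are smooth off the origin
(Theorems~\ref{t:cryst} and~\ref{t:ld}).

The key idea is taken from the work of Conache, Daletskii, Kondratiev and Pasurek
\cite{CDKP} on classical particles with unbounded spins, which builds on
\cite{KPR}. They bound a control functional of one cell by a constant plus an
arbitrarily small multiple of the same functional on other cells. A supremum over
cells then absorbs the second term, and the resulting moment bound does not depend
on the volume or on translation invariance. Their one-cell estimate comes from the
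Gibbs specification, which a quantum state does not have. We obtain it instead by
deleting the particles of a cell through localization in Fock space and comparing
free energies. The bound is uniform over all bounded $v$. This matters because the
cost of the gauge transformation is itself an inhomogeneous chemical potential.

Let us review what was known about (C) and (F). Mermin's theorem \cite{Me} on the
absence of planar crystals has been proved for classical particles in
\cite{FP,Ri}. For quantum systems there is the energy--entropy method of
\cite{FVV}, which starts from a given infinite-volume equilibrium state, and a
result for hard-core bosons at restricted activity \cite{SKS}. Large deviations of
the density were established for ideal quantum gases in \cite{LLS}. Gallavotti,
Lebowitz and Mastropietro \cite{GLM} treated rarefied Bose and Fermi gases and
certain weakly interacting fermions. They pointed out that the classical result
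needs no such restriction; we remove it in the quantum case. The absence of phase
transitions for $d=1$ is due to van Hove \cite{vH} for classical hard-core gases
and to Araki \cite{Ar} for quantum spin chains. See \cite{Su} for hard-core quantum
gases.

Section~\ref{s:model} describes the model and states the results.
Section~\ref{s:mom} contains the moment estimates. Questions (D), (C) and (F) are
treated in Sections~\ref{s:decay}, \ref{s:cryst} and~\ref{s:ld}. Three technical
lemmas are proved in Section~\ref{s:aux}.

\section{The model and main results}\label{s:model}

\subsection{Fock space and localization}

Fix $d\ge1$, the number $q$ of spin components, and the statistics. For an open set
$\Lambda\subset\R^d$, let $\fH_\Lambda$ be the symmetric or antisymmetric Fock
space over $L^2(\Lambda;\mathbb C^q)$. For a bounded real function $f$, let $N_f$
be multiplication by $\sum_if(x_i)$. We write $N_D:=N_{\one_D}$ and $N:=N_1$.

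A \emph{state} is a density matrix $\sigma$ on $\fH_\Lambda$ that commutes with
$N$. We put $\sigma(O):=\Tr\sigma O$ and $S(\sigma):=-\Tr\sigma\log\sigma$. If
$D\subset\Lambda$, then $\fH_D$ is both a subspace and a tensor factor of
$\fH_\Lambda$. A bounded number-preserving operator on this factor is said to be
\emph{localized} in $D$.

Let $\chi_1,\dots,\chi_m\ge0$ be Lipschitz functions with $\sum_a\chi_a^2=1$, and
put $\Lambda_a:=\Lambda\cap\{\chi_a>0\}$. The isometry $u\mapsto(\chi_au)_a$ lifts
to an isometry $\fH_\Lambda\to\bigotimes_a\fH_{\Lambda_a}$. Let
$\sigma_1,\dots,\sigma_m$ be the marginals of the image of $\sigma$. We use the
following standard facts, see \cite[Appendix]{HLS} and \cite{Le}.
\begin{itemize}
\item[(L1)] If $\gamma$ is the one-particle density matrix of $\sigma$, then that of
$\sigma_a$ is $\chi_a\gamma\chi_a$.
\item[(L2)] Sample positions from $\sigma$ and put each $x_i$, independently, into
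class $a$ with probability $\chi_a(x_i)^2$. Then class $a$ has the law of the
positions under $\sigma_a$.
\item[(L3)] $S(\sigma)\le\sum_aS(\sigma_a)$.
\item[(L4)] The states $\sigma$ and $\sigma_a$ have the same restriction to any
open set on which $\chi_a=1$.
\end{itemize}

\subsection{The model}

Let $\Lambda$ be bounded and open, and let $v:\R^d\to\R$ be bounded and measurable.
Let $\Phi:\R^d\to\R\cup\{+\infty\}$ be even, measurable and bounded below, with
positive part $\Phi^+$. Put
\[
T:=-\sum_i\Delta_i,\qquad U:=\sum_{i<j}\Phi(x_i-x_j),\qquad
U^+:=\sum_{i<j}\Phi^+(x_i-x_j).
\]
The \emph{Hamiltonian}
\[
H_\Lambda(v):=T+U-N_v
\]
is defined in the $n$-particle sector by its closed quadratic form on the functions
$\Psi\in H^1_0(\Lambda^n)$ with $\langle\Psi,U^+\Psi\rangle<\infty$. If there is a
hard core, $H_\Lambda(v)$ acts in the closure of this domain and
$e^{-\beta H_\Lambda(v)}$ is zero on the orthogonal complement. The closure is
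invariant under every $N_f$.

Fix $\beta\in(0,\infty)$. The \emph{partition function} and the \emph{Gibbs state}
are
\[
Z_\Lambda(v):=\Tr e^{-\beta H_\Lambda(v)}\ge1,\qquad
\Gamma_{\Lambda,v}:=Z_\Lambda(v)^{-1}e^{-\beta H_\Lambda(v)},
\]
with $Z_\emptyset:=1$. We omit $\Lambda$ and $v$ when they are clear. A state has
\emph{finite energy} if $\sigma(T+U^++N^2)<\infty$. For such states the Gibbs
variational principle reads
\begin{equation}\label{e:vp}
\cF(\sigma):=\sigma(H)-\beta^{-1}S(\sigma)
=-\beta^{-1}\log Z+\beta^{-1}S(\sigma|\Gamma)\ge-\beta^{-1}\log Z,
\end{equation}
where $S(\cdot|\cdot)$ is the relative entropy. Using each of two Gibbs states as a
trial state for the other, we get
\begin{equation}\label{e:pert}
\beta\,\Gamma_v(N_w)\le\log Z(v+w)-\log Z(v)\le\beta\,\Gamma_{v+w}(N_w).
\end{equation}
In particular, $Z(v)$ is non-decreasing in $v$.

\subsection{Assumptions on the interaction}

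For $k\in\Z^d$ let $Q_k:=k+[-\frac12,\frac12)^d$ and $N_k:=N_{Q_k}$. Two conditions
are in force throughout.
\begin{itemize}
\item[\textbf{(A1)}] \emph{Decay}: there are $\theta>0$, $R_0\ge1$ and $C_\Phi$ such
that $|\Phi(x)|\le C_\Phi|x|^{-d-\theta}$ for $|x|\ge R_0$. Decreasing $\theta$ if
necessary, we assume $\theta\ne1$.
\item[\textbf{(A2)}] \emph{Superstability}: there are $\varepsilon_0\in(0,1]$, $A>0$
and $B\ge0$ such that, as forms on every $\fH_\Lambda$,
\[
(1-\varepsilon_0)T+U\ge\sum_k\big(AN_k^2-BN_k\big).
\]
\end{itemize}
The third condition is used only in Theorem~\ref{t:cryst}.
\begin{itemize}
\item[\textbf{(A3)}] \emph{Smoothness}: $\Phi\in C^2(\R^d\setminus\{0\})$, and for
some $C$ and all $x\neq0$, $|x'-x|\le|x|/2$,
\[
|x|^2\,|\nabla^2\Phi(x')|\le C\big(\Phi^+(x)+(1+|x|)^{-d-\theta}\big).
\]
\end{itemize}

\begin{remark}
(i) A potential that is superstable in the sense of Ruelle \cite{Ru} satisfies (A2)
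with $\varepsilon_0=1$. This includes hard-core potentials obeying (A1).

(ii) The Lennard-Jones potential $|x|^{-12}-|x|^{-6}$ satisfies (A1)--(A3) for
$d\le3$.

(iii) For fermions and $d\le2$, Neumann bracketing gives
$T\ge\sum_k(cN_k^2-CN_k)$. Hence (A2) also holds for weak, purely attractive
potentials obeying (A1), the usual setting for Cooper pairing.
\end{remark}

\subsection{Notations}

We write $B(x,r)$ for the open ball and $|k|$ for the maximum norm of $k\in\Z^d$. A
\emph{box} is a product of bounded open intervals. Constants $C,c>0$ may depend on
$d,q,\beta,\Phi$ and on a bound $M$ for the chemical potentials involved. They never
depend on $\Lambda$ or otherwise on $v$. We set
\[
\alpha:=d-\min\{\theta,1\}<d,\qquad \psi_{kj}:=C_1(1+|k-j|)^{-d-\theta}.
\]
Here $C_1$ is so large that, for $x\in Q_k$ and $y\in Q_j$,
\begin{equation}\label{e:psi}
\Phi(x-y)\ge-\psi_{kj},\qquad\text{and}\qquad
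\Phi(x-y)\le\psi_{kj}\ \text{ if }|x-y|\ge R_0 .
\end{equation}

The \emph{control functional} of the cell $Q_k$ is the non-negative form
\[
E_k:=N_k^2+T_k+U_k^+,\qquad
U_k^+:=\sum_{i\ne j}\one_{Q_k}(x_i)\,\one_{\{|x_i-x_j|<R_0\}}\,\Phi^+(x_i-x_j),
\]
where $\langle\Psi,T_k\Psi\rangle:=\sum_i\int\one_{Q_k}(x_i)|\nabla_i\Psi|^2$.

The \emph{pressure} is
$p(\mu):=\lim_{L\to\infty}(\beta L^d)^{-1}\log Z_{(0,L)^d}(\mu)$. It exists by
Corollary~\ref{c:press}, and it is finite, convex and non-decreasing. Its one-sided
derivatives are denoted by $\rho_-(\mu)\le\rho_+(\mu)$. For all but countably many
$\mu$ they coincide, and their common value is the density.

Fix $n\ge1$ and $r\ge1$. An \emph{operator of charge $n$ at $x$} is
\[
O_x=\int\overline{F(z_1,\dots,z_n)}\,\mathsf a_{z_1}\cdots\mathsf a_{z_n}\,
dz_1\cdots dz_n ,
\]
where $\|F\|_2\le1$ and $F$ is supported in $B(x,r)^n$. Here $\mathsf a_z$ is the
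annihilation field, and spin indices are suppressed. The numbers
$\Gamma(O_x^*O_y)$ are the matrix elements of the $n$-particle reduced density
matrix between the two balls. The case $n=1$ tests Bose--Einstein condensation and
the case $n=2$ tests pairing.

\subsection{Main results}

Let $\Lambda_i\nearrow\R^d$ be boxes, let $|v_i|\le M$, and let $v_i=\mu$ on balls
that exhaust $\R^d$. Suppose the restrictions of $\Gamma_{\Lambda_i,v_i}$ to each
bounded open set converge in trace norm. The family of limits is then called a
\emph{limit state}.

\begin{theorem}[Existence and a priori estimates]\label{t:apriori}
Let $\Lambda$ be bounded and open and let $|v|\le M$.
\begin{enumerate}
\item[(i)] $\sup_k\Gamma_{\Lambda,v}(E_k)\le C$.
\item[(ii)] For each $\lambda>0$ there is $C_\lambda$ such that, whenever
$0\le\lambda_k\le\lambda$,
\[
\Gamma_{\Lambda,v}\Big(\exp\sum_k\lambda_kN_k\Big)
\le\exp\Big\{C_\lambda\sum_k\lambda_k\Big\}.
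\]
\item[(iii)] Every sequence $\Gamma_{\Lambda_i,v_i}$ as above has a subsequence that
converges to a limit state.
\end{enumerate}
\end{theorem}

The next theorem is our main result.

\begin{theorem}[Decay of correlations]\label{t:decay}
Let $\Lambda$ be a box, $x,y\in\Lambda$ and $R:=|x-y|$. Let $|v|\le M$, with
$v=\mu$ on $B(x,2R)$. Let $O_x,O_y$ be operators of charge $n$ at $x$ and $y$.
\begin{enumerate}
\item[(i)] Let $d=2$. Then
\begin{equation}\label{e:main}
|\Gamma_{\Lambda,v}(O_x^*O_y)|\le C\,(1+R)^{-\eta}
\qquad\text{for every}\qquad 0<\eta<\frac{n^2}{4\pi\beta\rho_+(\mu)} .
\end{equation}
\item[(ii)] Let $d=1$. Then $|\Gamma_{\Lambda,v}(O_x^*O_y)|\le Ce^{-\nu R}$ for every
$0<\nu<\nu_n$, where
\[
\nu_n:=\sup_{\kappa>0}\big\{n\kappa-\beta\,[p(\mu+\kappa^2)-p(\mu)]\big\}>0 .
\]
\end{enumerate}
Here $C$ depends also on $\mu$, $n$, $r$ and on $\eta$ or $\nu$.
\end{theorem}

\begin{remark}
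Take $d=2$, $v\equiv\mu$ and a square of side $L\ge1$. By \eqref{e:main} and
Schur's test, the largest eigenvalue of the one-particle density matrix is at most
$CL^{2-\eta}$ for every $\eta<\min\{2,1/(4\pi\beta\rho_+)\}$. Thus the condensate
density vanishes like a power of the volume.
\end{remark}

\begin{theorem}[Absence of crystalline order]\label{t:cryst}
Let $d\le2$ and assume \emph{(A3)}. Let $L\ge2$, $B(0,L+1)\subset\Lambda$,
$|v|\le M$ and $v=\mu$ on $B(0,L)$. If $O$ is localized in $B(0,\sqrt L)$ and
$O^{e}$ is its translate by a vector $e$ with $|e|\le1$, then
\[
|\Gamma_{\Lambda,v}(O^{e})-\Gamma_{\Lambda,v}(O)|\le C\,\|O\|\,(\log L)^{-1/2}.
\]
In particular, every limit state is translation invariant.
\end{theorem}

\begin{theorem}[Density fluctuations]\label{t:ld}
\begin{enumerate}
\item[(i)] Let $d\ge1$ and $\mu\in\R$. Let $D_\ell$ be a cube of side $\ell$ and let
$\Lambda_\ell\supset D_\ell$ be bounded and open. Under $\Gamma_{\Lambda_\ell,\mu}$,
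and under any limit state, $\ell^{-d}N_{D_\ell}$ satisfies as $\ell\to\infty$ the
large deviation principle with speed $\ell^d$ and good rate function
\[
I(\rho)=\beta\sup_{\mu'\in\R}\big\{(\mu'-\mu)\rho-p(\mu')+p(\mu)\big\}.
\]
\item[(ii)] If $d=1$ and $\theta>1$, then $p$ is continuously differentiable on $\R$.
\end{enumerate}
\end{theorem}

By Theorem~\ref{t:apriori}(ii), convergence to a limit state extends to $O_x^*O_y$
and to exponentials of local particle numbers. Hence the bounds of
Theorem~\ref{t:decay} hold in every limit state.

\subsection{Comments}

\textbf{1.} Superstability estimates for quantum gases were obtained with Wiener
integrals in \cite{ENP} for Boltzmann statistics and by Park \cite{Pa1,Pa2} for
bosons. In particular, for a class of Bose gases the bound on
$\Gamma(e^{\lambda N_k})$ is due to Park. We use Theorem~\ref{t:apriori} as a tool.
What we need from it is the uniformity in $v$ and the control of local kinetic and
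potential energy. For recent classical estimates of this kind see \cite{PV}.

\textbf{2.} Since $\rho_s\le\rho$, the bound \eqref{e:main} agrees with the
prediction of \cite{KK,Po}. It should be nearly optimal in a cold superfluid, where
$\rho_s$ is expected to be close to $\rho$. We prove no lower bound on correlations,
so this optimality remains a prediction. In three dimensions one cannot expect
decay at all temperatures; a condensate in the dilute gas is obtained in the recent
preprint \cite{OA}.

\textbf{3.} All results concern the grand canonical ensemble. Hard cores are allowed
except in Theorem~\ref{t:cryst}. Theorem~\ref{t:ld}(ii) excludes jumps of the
density, but does not assert analyticity of $p$ or uniqueness of the limit state.

\section{Moment estimates}\label{s:mom}

\subsection{One-cell estimates}

The next two lemmas are proved in Section~\ref{s:aux}. The first says that the free
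energy dominates the control functionals.

\begin{lemma}\label{l:coer}
Suppose $\Lambda$ meets at most $n_\Lambda$ cells and $|v|\le M$. Then
$Z_\Lambda(v)\le e^{Cn_\Lambda}$, and $\Gamma_{\Lambda,v}$ has finite energy. For
every state $\sigma$ of finite energy on $\fH_\Lambda$,
\[
\cF(\sigma)\ge c\sum_k\sigma(E_k)-Cn_\Lambda .
\]
\end{lemma}

\begin{lemma}\label{l:split}
Let $\sigma$ have finite energy and let $\sigma_a$ be its localizations. Let $\cK_a$
be the set of $k$ such that $Q_k$ meets $\{\chi_a>0\}$, and put
$g:=\sum_a|\nabla\chi_a|^2$. Then each $\sigma_a$ has finite energy, and
\begin{equation}\label{e:split}
\sum_a\cF(\sigma_a)\le\cF(\sigma)+\sigma(N_g)
+\sum_{a<b}\ \sum_{k\in\cK_a,\,j\in\cK_b}\psi_{kj}\,\sigma(N_kN_j).
\end{equation}
\end{lemma}

We now derive the quantum counterpart of the weak dependence estimate in
\cite[Section 3.1]{CDKP}. There the coefficient $\delta$ is small because the
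interaction is more than quadratically superstable. Here we make it small by
averaging over the position of the boundary of a large cell, in the spirit of
\cite{Ru}.

\begin{proposition}\label{p:cell}
For every $\delta>0$ there are $\ell\in\mathbb N$ and $\Xi_\delta<\infty$,
independent of $\Lambda$ and of $v$ with $|v|\le M$, such that the numbers
$s_i:=\sum_{|k-i|\le\ell}\Gamma_{\Lambda,v}(E_k)$ satisfy
\begin{equation}\label{e:cell}
s_i\le\Xi_\delta+\delta\sup_{j\in\Z^d}s_j,\qquad i\in\Z^d .
\end{equation}
\end{proposition}

\begin{proof}
Write $m_k:=\Gamma(E_k)$. Take integers $\ell\ge R_0+1$ and $2\ell\le b<3\ell$. Let
$\chi_1=\cos\omega$ and $\chi_2=\sin\omega$, where
\[
\omega(x):=\tfrac\pi2\min\big\{1,\,(|x-i|_\infty-b-\tfrac12)_+\big\}.
\]
Then $\cK_1=\{k:|k-i|\le b+1\}$ and $\cK_2=\{j:|j-i|\ge b+1\}$. The function $g$ is
bounded, and vanishes a.e.\ outside the cells of $\cK_1\cap\cK_2$.

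The state $\Gamma_2$ is a trial state in $\Lambda$, so $\cF(\Gamma_2)\ge\cF(\Gamma)$
by \eqref{e:vp}. We use \eqref{e:split} with $N_k\le N_k^2$ and
$2N_kN_j\le N_k^2+N_j^2$. The term $\Gamma(N_g)$ is absorbed by the terms with
$k=j$, and we obtain
\[
\cF(\Gamma_1)\le C\sum_{|k-i|\le b+1\le|j-i|}\psi_{kj}(m_k+m_j).
\]
By (L4), $\Gamma_1(E_k)=m_k$ for $|k-i|\le\ell$. Hence Lemma~\ref{l:coer} gives
$\cF(\Gamma_1)\ge cs_i-C\ell^d$.

Now average over the $\ell$ values of $b$. A pair $(k,j)$ occurs for at most
$\min\{\ell,1+|k-j|\}$ of them, and only if $|k-i|\le3\ell$. Writing $j=k+z$, we get
\[
s_i\le C\ell^d+C\sum_{z\in\Z^d}\psi_{0z}\min\Big\{1,\frac{1+|z|}{\ell}\Big\}
\sum_{|k-i|\le3\ell}(m_k+m_{k+z}).
\]
The inner sum is at most $2\cdot3^d\sup_js_j$. The remaining sum over $z$ tends to
zero as $\ell\to\infty$, by dominated convergence. Since $C$ does not depend on
$\ell$, this proves \eqref{e:cell}.
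\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:apriori}(i)]
By Lemma~\ref{l:coer}, $\sup_js_j$ is finite. Take $\delta=\frac12$ in
\eqref{e:cell} and pass to the supremum over $i$. This gives
$\sup_js_j\le2\Xi_{1/2}$.
\end{proof}

Together with \eqref{e:pert}, this shows that for $|v|\le M$ and $0\le w\le M$,
\begin{equation}\label{e:lin}
\log Z_\Lambda(v+w)-\log Z_\Lambda(v)\le C\sum_k\sup_{Q_k}w .
\end{equation}

\subsection{Exponential moments}

The following trace inequality reduces both exponential moments and complex gauge
transformations to a change of the chemical potential. It is proved in
Section~\ref{s:aux}. For $a=b$ it is a version, for unbounded operators, of the
inequality used in \cite{KT,BFU}.

\begin{lemma}\label{l:trace}
Let $a,b$ be bounded real Lipschitz functions, and put
\[
w:=\beta^{-1}(a-b)+\max\{|\nabla a|^2,|\nabla b|^2\}.
\]
Then, with $\|\cdot\|_1$ denoting the trace norm,
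\[
\big\|e^{N_a}e^{-\beta H_\Lambda(v)}e^{-N_b}\big\|_1\le Z_\Lambda(v+w).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:apriori}(ii) and (iii)]
(ii) Put $a(x):=\sum_k\lambda_k(1-\dist(x,Q_k))_+$ and $b:=0$. Then
$\sum_k\lambda_kN_k\le N_a$ and
\[
0\le w\le C(1+\lambda)\sum_k\lambda_k\one_{\{\dist(\cdot,Q_k)\le1\}}.
\]
By Lemma~\ref{l:trace}, $\Gamma(e^{N_a})\le Z(v+w)/Z(v)$. Now apply \eqref{e:lin}.

(iii) Let $D$ be bounded and open. Choose $\chi_1=1$ on $D$, with support in a ball
$D'$. By (L1) and part (i), the corresponding localizations of
$\Gamma_{\Lambda_i,v_i}$ are states on $\fH_{D'}$ with a uniformly bounded
expectation of $T+N$. This operator has compact resolvent on $\fH_{D'}$, so these
states are precompact in trace norm. By (L4), so are the restrictions to $D$. A
diagonal argument finishes the proof.
\end{proof}

\subsection{Volume estimates}

The a priori bound allows us to cut a box out of the system at a cost smaller than
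its volume.

\begin{lemma}\label{l:cut}
Let $\Lambda$ be bounded and open, $|v|\le M$ and $\ell\ge1$. If $D$ is a box with
sides at most $\ell$, then
\[
\big|\log Z_\Lambda(v)-\log Z_{\Lambda\cap D}(v)
-\log Z_{\Lambda\setminus\overline D}(v)\big|\le C\ell^\alpha .
\]
\end{lemma}

\begin{proof}
Let $\omega(x):=\frac\pi2\min\{1,(\dist(x,\partial D)-R_0)_+\}$, and put
\[
\chi_1:=\one_D\sin\omega,\qquad\chi_2:=\one_{D^c}\sin\omega,\qquad\chi_3:=\cos\omega .
\]
The sets $D':=\{\chi_1>0\}$ and $D'':=\{\chi_2>0\}$ are at distance at least $R_0$.
The set $\cK_3$ has at most $C\ell^{d-1}$ elements. If $k\in\cK_1$ is at distance $t$
from $\partial D$, then $\sum_{j\in\cK_2}\psi_{kj}\le C(1+t)^{-\theta}$. Therefore
\begin{equation}\label{e:cross}
\sum_{a<b}\ \sum_{k\in\cK_a,\,j\in\cK_b}\psi_{kj}
\le C\ell^{d-1}\sum_{0\le t\le\ell}(1+t)^{-\theta}\le C\ell^\alpha .
\end{equation}

Apply \eqref{e:split} to $\Gamma=\Gamma_{\Lambda,v}$. By \eqref{e:cross} and
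Theorem~\ref{t:apriori}(i), the error terms are at most $C\ell^\alpha$. By
Lemma~\ref{l:coer}, $\cF(\Gamma_3)\ge-C\ell^{d-1}$. Bounding $\cF(\Gamma_1)$ and
$\cF(\Gamma_2)$ from below by \eqref{e:vp}, we find
\[
\log Z_\Lambda\le\log Z_{\Lambda\cap D'}+\log Z_{\Lambda\cap D''}+C\ell^\alpha .
\]

Conversely, use $\Gamma_{\Lambda\cap D',v}\otimes\Gamma_{\Lambda\cap D'',v}$ as a
trial state in $\Lambda$. Its free energy is the sum of the two free energies plus
the mean interaction between the two parts. By \eqref{e:psi}, \eqref{e:cross} and
Theorem~\ref{t:apriori}(i), this interaction is at most $C\ell^\alpha$. Hence
\begin{equation}\label{e:cut0}
\big|\log Z_\Lambda-\log Z_{\Lambda\cap D'}-\log Z_{\Lambda\cap D''}\big|
\le C\ell^\alpha .
\end{equation}
Finally, apply \eqref{e:cut0} with $\Lambda\cap D$ and with
$\Lambda\setminus\overline D$ in place of $\Lambda$. In each case one of the two
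pieces is empty. The three estimates together give the claim.
\end{proof}

\begin{corollary}\label{c:press}
The pressure exists. For $|\mu|\le M$, $\ell\ge1$ and every box $D$ with sides at
most $\ell$,
\begin{equation}\label{e:press}
\big|\log Z_D(\mu)-\beta|D|\,p(\mu)\big|\le C\ell^\alpha .
\end{equation}
\end{corollary}

\begin{proof}
Tile $\R^d$ by translates of $D$ and remove them from $(0,L)^d$ one at a time, using
Lemma~\ref{l:cut}. There are $L^d/|D|+O(L^{d-1})$ complete tiles and $O(L^{d-1})$
incomplete ones. By Lemma~\ref{l:coer}, $\log Z$ is bounded on the incomplete tiles.
So every limit point of $L^{-d}\log Z_{(0,L)^d}(\mu)$ is within $C\ell^\alpha/|D|$ of
$|D|^{-1}\log Z_D(\mu)$. Taking for $D$ larger and larger cubes shows that the limit
point is unique. The same estimate then gives \eqref{e:press}.
\end{proof}

The next corollary supplies the exact constant in \eqref{e:main}.

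\begin{corollary}\label{c:dens}
For $\mu\in\R$ and $\varepsilon>0$ there are $\ell\ge1$ and $\delta>0$ with the
following property. Let $\Lambda$ be a box and $D$ a cube of side $\ell$. Let
$|v|\le M$, with $\mu\le v\le\mu+\delta$ on $D$. Then
\[
\Gamma_{\Lambda,v}(N_D)\le(\rho_+(\mu)+\varepsilon)\,\ell^d .
\]
\end{corollary}

\begin{proof}
Let $0<t\le1$ and $\delta:=t^2$. The set $\Lambda\cap D$ is a box or is empty. By
\eqref{e:pert}, Lemma~\ref{l:cut}, monotonicity in $v$ and \eqref{e:press},
\begin{align*}
\beta t\,\Gamma_{\Lambda,v}(N_D)
&\le\log Z_\Lambda(v+t\one_D)-\log Z_\Lambda(v)\\
&\le\log Z_{\Lambda\cap D}(\mu+t+t^2)-\log Z_{\Lambda\cap D}(\mu)+C\ell^\alpha\\
&\le\beta\ell^d\,[p(\mu+t+t^2)-p(\mu)]+C\ell^\alpha .
\end{align*}
Choose first $t$ small and then $\ell$ large.
\end{proof}

\section{Decay of correlations}\label{s:decay}

We first apply the complex rotation of \cite{MS,KT} in a form that allows unbounded
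observables.

\begin{lemma}\label{l:rot}
Let $\mathcal B:=B(x,r)\cup B(y,r)$. Let $a$ be bounded and Lipschitz, with $a=-h$ on
$B(x,r)$ and $a=h$ on $B(y,r)$. Put $\phi:=(1-\dist(\cdot,\mathcal B))_+$ and
\begin{equation}\label{e:w}
w:=\beta^{-1}\phi+\max\{|\nabla(a+\phi)|^2,|\nabla a|^2\}.
\end{equation}
Then, with a constant $C_n$ depending only on $n$,
\begin{equation}\label{e:rot}
|\Gamma_v(O_x^*O_y)|\le C_n\,e^{-2nh}\,\frac{Z(v+w)}{Z(v)} .
\end{equation}
\end{lemma}

\begin{proof}
The operator $O:=O_x^*O_y$ commutes with $N$ and with $N_{\mathcal B}$. On the
subspace $N_{\mathcal B}=m$ its norm is at most $m^n$. Since
$N_\phi\ge N_{\mathcal B}$, we have
$\|Oe^{-N_\phi}\|\le\sup_m m^ne^{-m}=:C_n$.

The operator $O$ annihilates $n$ particles where $a=h$ and creates $n$ particles where
$a=-h$. Hence $e^{N_a}Oe^{-N_a}=e^{-2nh}O$. In each sector of fixed particle number
all these operators are bounded, and cyclicity of the trace gives
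\[
\Tr\big(Oe^{-\beta H}\big)
=e^{-2nh}\,\Tr\big(Oe^{-N_\phi}\cdot e^{N_{a+\phi}}e^{-\beta H}e^{-N_a}\big).
\]
Sum over the sectors and apply Lemma~\ref{l:trace}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:decay}]
By Theorem~\ref{t:apriori}(ii),
$|\Gamma(O_x^*O_y)|\le\Gamma(N_{\mathcal B}^n)\le C$. We may therefore assume that
$R$ exceeds any given constant.

(i) Choose $\varepsilon>0$ such that $\bar\rho:=\rho_+(\mu)+\varepsilon$ satisfies
$\eta\le n^2/(4\pi\beta\bar\rho)$. Put
\[
\kappa:=\frac{n}{4\pi\beta\bar\rho},\qquad
a:=\kappa\,(f_y-f_x),\qquad
f_x(z):=\Big(\log\frac{R}{2\max\{|z-x|,r\}}\Big)_+ .
\]
Lemma~\ref{l:rot} applies with $h=\kappa\log(R/2r)$. The function $w$ in \eqref{e:w}
satisfies $0\le w\le C$, uniformly in $R$. At distance more than $r+1$ from $x$ and
$y$,
\begin{equation}\label{e:wfar}
w(z)=\kappa^2\Big(\frac{\one_{\{|z-x|<R/2\}}}{|z-x|^2}
+\frac{\one_{\{|z-y|<R/2\}}}{|z-y|^2}\Big).
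\end{equation}

Take $\ell$ and $\delta$ from Corollary~\ref{c:dens}, with $M$ increased so that it
bounds $|v+w|$. Choose $r_1\ge r+1+2\ell$ with $\kappa^2/r_1^2\le\delta$. Tile the
plane by squares $D$ of side $\ell$.

A bounded number of squares come within distance $r_1$ of $\{x,y\}$. By
Theorem~\ref{t:apriori}(i), they contribute at most $C$ to $\Gamma_{v+w}(N_w)$.

Let $\mathcal D$ be the family of the other squares on which $w$ is not identically
zero. For large $R$ they lie in $B(x,2R)$. Hence $\mu\le v+w\le\mu+\delta$ on each of
them, and $\Gamma_{v+w}(N_D)\le\bar\rho\,\ell^2$. For $z\in D\in\mathcal D$,
\[
\sup_{z'\in D}|z'-x|^{-2}\le|z-x|^{-2}+C\ell\,|z-x|^{-3},
\]
and likewise for $y$. Integrating, we obtain from \eqref{e:wfar}
\[
\sum_{D\in\mathcal D}\ell^2\sup_Dw\le2\cdot2\pi\kappa^2\log R+C .
\]
By \eqref{e:pert}, it follows that
\[
\log\frac{Z(v+w)}{Z(v)}\le\beta\,\Gamma_{v+w}(N_w)
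\le4\pi\beta\bar\rho\,\kappa^2\log R+C .
\]
Inserting this into \eqref{e:rot} gives
\[
|\Gamma(O_x^*O_y)|\le CR^{-2n\kappa+4\pi\beta\bar\rho\kappa^2}
=CR^{-n^2/(4\pi\beta\bar\rho)}\le CR^{-\eta}.
\]

(ii) Since $p$ is locally Lipschitz, $\nu_n>0$. Say $x<y$, and choose $\kappa>0$ with
\[
n\kappa-\beta\,[p(\mu+\kappa^2)-p(\mu)]>\nu .
\]
Let $a$ rise with slope $\kappa$ from $-h$ to $h$ on $[x+r,y-r]$ and be constant on
either side. Thus $2h=\kappa(R-2r)$. With $D:=(x,y)\subset\Lambda$,
\[
w\le\kappa^2\one_D+C\,\one_{B(x,r+2)\cup B(y,r+2)} .
\]
By \eqref{e:lin}, Lemma~\ref{l:cut} and \eqref{e:press},
\[
\log\frac{Z(v+w)}{Z(v)}\le\beta R\,[p(\mu+\kappa^2)-p(\mu)]+CR^\alpha .
\]
As $\alpha<1$, the claim follows from \eqref{e:rot}.
\end{proof}

\section{Absence of crystalline order}\label{s:cryst}

We deform space in two opposite directions, as in \cite{FP,FVV}. The second-order
cost of the deformation is controlled by Theorem~\ref{t:apriori}(i).

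\begin{proof}[Proof of Theorem~\ref{t:cryst}]
We may assume that $L$ is large. Let $\zeta$ be smooth, with $\zeta=1$ on
$(-\infty,\frac12]$ and $\zeta=0$ on $[1,\infty)$. Put
$\tau(x):=\zeta(\log|x|/\log L)$. Then
\[
|\nabla\tau(x)|+|\nabla^2\tau(x)|
\le\frac{C\,\one_{\{\sqrt L\le|x|\le L\}}}{|x|\log L}\le\frac12 .
\]
Let $G(z)$ be the supremum of $|\nabla\tau|^2+|\nabla^2\tau|^2$ over $B(z,R_0+2)$.
Since $d\le2$,
\begin{equation}\label{e:G}
\sum_{k\in\Z^d}G(k+z)\le\frac{C}{\log L}\qquad\text{for all }z\in\R^d .
\end{equation}

The maps $\Theta_\pm(x):=x\pm\tau(x)e$ are diffeomorphisms of $\R^d$, with Jacobians
$J_\pm=1\pm e\cdot\nabla\tau$. They are the identity outside $B(0,L)$, so they
preserve $\Lambda$ and $v$. Define unitaries $W_\pm$ by
$(W_\pm u)\circ\Theta_\pm=J_\pm^{-1/2}u$. Let $\Gamma^\pm$ be the images of $\Gamma$
under their second quantizations. For a form $X$ write
$\Delta X:=\Gamma^+(X)+\Gamma^-(X)-2\Gamma(X)$. Then $\Delta N_v=0$.

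\emph{Kinetic energy.} A change of variables gives
\[
\|\nabla W_\pm u\|_2^2=\int\big|(D\Theta_\pm)^{-\top}
\big(\nabla u-\tfrac12u\,\nabla\log J_\pm\big)\big|^2dx .
\]
The integrand is a quadratic form in $(u,\nabla u)$. Its coefficients are smooth
functions of $\pm(\nabla\tau,\nabla^2\tau)$, and it equals $|\nabla u|^2$ where these
vanish. The first-order terms cancel in the sum over the two signs. Therefore
\[
\Delta T\le C\sum_kG(k)\,\Gamma(T_k+N_k)\le C/\log L .
\]

\emph{Interaction.} For $x\ne y$ let $z:=x-y$ and $z':=(\tau(x)-\tau(y))e$. Then
$|z'|\le|z|/2$, and (A3) gives
\[
\Phi(z+z')+\Phi(z-z')-2\Phi(z)
\le C\,\frac{|z'|^2}{|z|^2}\,\big(\Phi^+(z)+(1+|z|)^{-d-\theta}\big).
\]
If $x\in Q_k$ and $y\in Q_j$, then $|z'|^2/|z|^2\le\int_0^1G(k+t(j-k))\,dt$. If also
$|z|<R_0$, this ratio is at most $G(k)$. By \eqref{e:psi},
\[
\Delta U\le C\sum_kG(k)\,\Gamma(U_k^+)
+C\sum_{k,j}\psi_{kj}\,\Gamma(N_kN_j)\int_0^1G(k+t(j-k))\,dt .
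\]
All the expectations are bounded by Theorem~\ref{t:apriori}(i). In the double sum, fix
$j-k$ and sum over $k$ using \eqref{e:G}. This yields $\Delta U\le C/\log L$.

\emph{Conclusion.} These bounds show that $\Gamma^\pm$ have finite energy. They have
the same entropy as $\Gamma$, so by \eqref{e:vp}
\[
S(\Gamma^+|\Gamma)+S(\Gamma^-|\Gamma)=\beta\,\Delta H\le C/\log L .
\]
Both relative entropies are non-negative. Pinsker's inequality
$\|\Gamma^+-\Gamma\|_1^2\le2S(\Gamma^+|\Gamma)$ now gives
$\|\Gamma^+-\Gamma\|_1\le C(\log L)^{-1/2}$. On functions supported in $B(0,\sqrt L)$,
the unitary $W_+$ is the translation by $e$. Hence $\Gamma^+(O^e)=\Gamma(O)$, and the
theorem follows.
\end{proof}

\section{Density fluctuations}\label{s:ld}

\subsection{The generating function}

Put $\cP(\lambda):=\beta\,[p(\mu+\lambda/\beta)-p(\mu)]$. The function $I$ of
Theorem~\ref{t:ld} is the Legendre transform of $\cP$.

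\begin{proposition}\label{p:mgf}
Let $\ell\ge1$, and let $D_1,D_2\subset\Lambda$ be disjoint boxes, possibly empty,
with sides at most $\ell$. Let $|v|\le M$, with $v=\mu$ on $D_1\cup D_2$. For
$|\lambda_1|,|\lambda_2|\le\lambda$,
\begin{equation}\label{e:mgf}
\Big|\log\Gamma_{\Lambda,v}\big(e^{\lambda_1N_{D_1}+\lambda_2N_{D_2}}\big)
-|D_1|\,\cP(\lambda_1)-|D_2|\,\cP(\lambda_2)\Big|\le C_\lambda\,\ell^\alpha .
\end{equation}
The same holds in every limit state.
\end{proposition}

\begin{proof}
Let $\phi:=\lambda_1\one_{D_1}+\lambda_2\one_{D_2}$. The Golden--Thompson inequality,
applied in each sector, gives
\[
\Gamma(e^{N_\phi})\ge Z(v+\phi/\beta)/Z(v).
\]
For the upper bound put $a(x):=\sup_y\{\phi(y)-2\lambda|x-y|\}$. This function is
Lipschitz, satisfies $\phi\le a\le\lambda$, and equals $\phi$ at distance more than
$1$ from $\partial D_1\cup\partial D_2$. By Lemma~\ref{l:trace} with $b=0$, followed
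by \eqref{e:lin},
\[
\Gamma(e^{N_\phi})\le\frac{Z(v+a/\beta+|\nabla a|^2)}{Z(v)}
\le e^{C_\lambda\ell^{d-1}}\,\frac{Z(v+\phi/\beta)}{Z(v)} .
\]
Now cut $D_1$ and $D_2$ out of both partition functions by Lemma~\ref{l:cut}. The
exterior factors cancel, and \eqref{e:press} gives \eqref{e:mgf}. The estimate is
uniform in $\Lambda$ and $v$, so it passes to limit states.
\end{proof}

\subsection{Proof of Theorem~\ref{t:ld}}

Particle numbers commute, so we treat them as ordinary random variables.

\begin{proof}[Proof of (i)]
By \eqref{e:mgf}, the scaled logarithmic generating function of $N_{D_\ell}$ converges
to the finite function $\cP$. Chebyshev's inequality gives the upper bound, and $I$ is
a good rate function.

We turn to the lower bound, where $\cP$ need not be differentiable. The function $I$
is convex and lower semicontinuous, so it suffices to treat points $\rho$ in the
relative interior of its domain. Such a point is a subgradient of $\cP$ at some
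$\lambda_0$. Thus
\[
\rho=t\,\cP'(\lambda_0+)+(1-t)\,\cP'(\lambda_0-)\qquad\text{for some }t\in[0,1].
\]
Split the cube into two boxes $D_1,D_2$ with volume fractions $t$ and $1-t$. Take
points of differentiability $\lambda_1>\lambda_0>\lambda_2$, and put
$\rho_i:=\cP'(\lambda_i)$.

Tilt the law by $e^{\lambda_1N_{D_1}+\lambda_2N_{D_2}}$. By \eqref{e:mgf} and
Chebyshev's inequality, $\ell^{-d}(N_{D_1},N_{D_2})$ converges in probability to
$(t\rho_1,(1-t)\rho_2)$ under the tilted law. Undoing the tilt, we find that for every
open set $\mathcal O$ containing $t\rho_1+(1-t)\rho_2$,
\[
\liminf_{\ell\to\infty}\ell^{-d}\log\mathbb P\big(\ell^{-d}N_{D_\ell}\in\mathcal O\big)
\ge-t\,[\lambda_1\rho_1-\cP(\lambda_1)]-(1-t)\,[\lambda_2\rho_2-\cP(\lambda_2)].
\]
Let $\lambda_1,\lambda_2\to\lambda_0$. Then $t\rho_1+(1-t)\rho_2\to\rho$, and the
right-hand side tends to $-[\lambda_0\rho-\cP(\lambda_0)]=-I(\rho)$.
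\end{proof}

\begin{proof}[Proof of (ii)]
We use Landau's domain wall argument, cf.\ \cite{SS}. Now $\alpha=0$. For
$|\lambda_i|\le1$, the error in \eqref{e:mgf} is therefore bounded by a constant $C_0$
that does not depend on the lengths of the intervals.

Suppose $\rho_-<\rho_+$ at some $\mu$. Fix an integer $m\ge2$. Under
$\Gamma_{(0,m\ell),\mu}$, let $X_i$ be the number of particles in
$((i-1)\ell,i\ell)$ divided by $\ell$, for $1\le i\le m$. For fixed $K>0$,
\eqref{e:mgf} gives
\[
\limsup_{\ell\to\infty}\mathbb E\,e^{\pm KX_i}\le e^{C_0\pm K\rho_\pm}.
\]
So along a subsequence $(X_1,\dots,X_m)$ converges in law, together with all its
exponential moments, to a random vector $Y$. Letting $K\to\infty$ shows that
$Y\in[\rho_-,\rho_+]^m$ almost surely.

For $1\le j<m$, apply \eqref{e:mgf} with $D_1=(0,j\ell)$, $D_2=(j\ell,m\ell)$ and
$\lambda_1=-\lambda_2=K/\ell$. By convexity, $\cP(\lambda)\ge\lambda\rho_\pm$. In the
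limit we obtain
\[
\mathbb E\exp\Big\{K\sum_{i\le j}(Y_i-\rho_+)+K\sum_{i>j}(\rho_--Y_i)\Big\}\ge e^{-C_0}.
\]
Every term in the exponent is non-positive. Letting $K\to\infty$, we conclude that
\[
\mathbb P\big(Y_i=\rho_+\text{ for }i\le j,\ \ Y_i=\rho_-\text{ for }i>j\big)
\ge e^{-C_0}.
\]
These $m-1$ events are disjoint, which is impossible for $m>1+e^{C_0}$. Hence $p$ is
differentiable everywhere. Being convex, it is continuously differentiable.
\end{proof}

\section{Proofs of auxiliary results}\label{s:aux}

\begin{proof}[Proof of Lemma~\ref{l:coer}]
Put $K:=(1-\varepsilon_0)T+U+BN$. By (A2), $K\ge A\sum_kN_k^2$. By \eqref{e:psi},
\[
U^+\le U+\sum_{k,j}\psi_{kj}N_kN_j\le K+C\sum_kN_k^2\le CK .
\]
Hence $\sum_kE_k\le C(T+K)$. Moreover, $(B+M+1)N\le\frac12K+Cn_\Lambda$. Therefore
\begin{equation}\label{e:op}
H\ge\varepsilon_0T+K-(B+M)N\ge H_0+c\sum_kE_k-Cn_\Lambda,
\qquad H_0:=\tfrac{\varepsilon_0}{2}T+N .
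\end{equation}
The Dirichlet heat kernel is dominated by the free one. For either statistics this
gives
\[
\log\Tr e^{-\beta H_0}\le q\sum_{j\ge1}\frac{e^{-\beta j}}{j}\,
\frac{|\Lambda|}{(2\pi\beta\varepsilon_0j)^{d/2}}\le Cn_\Lambda .
\]
By \eqref{e:op} and the min--max principle, $Z\le e^{Cn_\Lambda}$. The same argument
applies at inverse temperature $\beta/2$, so $\Gamma(H)<\infty$. By \eqref{e:op},
$\Gamma$ then has finite energy. Finally, the variational principle for $H_0$ gives
$\sigma(H_0)-\beta^{-1}S(\sigma)\ge-Cn_\Lambda$. Together with \eqref{e:op}, this is
the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:split}]
By (L1) and the identity $\sum_a|\nabla(\chi_au)|^2=|\nabla u|^2+g|u|^2$,
\[
\sum_a\sigma_a(T)=\sigma(T)+\sigma(N_g),\qquad\sum_a\sigma_a(N_v)=\sigma(N_v).
\]
By (L2), $\sigma_a(U^++N^2)\le\sigma(U^++N^2)$, so each $\sigma_a$ has finite energy.
Again by (L2), $\sigma(U)-\sum_a\sigma_a(U)$ is the mean interaction between particles
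of different classes. By \eqref{e:psi}, it is at least
\[
-\sum_{a<b}\ \sum_{k\in\cK_a,\,j\in\cK_b}\psi_{kj}\,\sigma(N_kN_j).
\]
Adding these relations and using (L3), we obtain \eqref{e:split}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:trace}]
We combine Agmon's identity \cite{Ag} with the usual majorization argument for singular
values \cite{Bh}. It suffices to work in one sector, within the closure of the form
domain. There every $N_f$ is bounded and $H(v+w)$ has compact resolvent. Let
$\epsilon_1\le\epsilon_2\le\dots$ be its eigenvalues, and let $\mathfrak h_v$ denote the
form of $H(v)$. For $0\le t\le\beta$ put
\[
c_t:=b+\tfrac t\beta(a-b),\qquad V_t:=e^{N_{c_t}}e^{-tH(v)}e^{-N_b}.
\]

Given a vector $u$, let $u_t:=V_tu=e^{N_{c_t}}\xi_t$. For $t>0$ the vector $\xi_t$ is
in the domain of $H(v)$, and $\dot\xi_t=-H(v)\xi_t$. Multiplication by $e^{N_{c_t}}$
preserves the form domain. For a real Lipschitz function $f$ we have pointwise
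\[
\re\big(\nabla(e^{2f}\bar\xi)\cdot\nabla\xi\big)
=|\nabla(e^f\xi)|^2-|\nabla f|^2\,|e^f\xi|^2 .
\]
Take $f=N_{c_t}$, for which $|\nabla f|^2=N_{|\nabla c_t|^2}$. By convexity,
$|\nabla c_t|^2\le\max\{|\nabla a|^2,|\nabla b|^2\}$. Hence
\begin{equation}\label{e:diss}
\re\langle u_t,\dot u_t\rangle
=-\mathfrak h_v(u_t)+\big\langle u_t,N_{(a-b)/\beta+|\nabla c_t|^2}\,u_t\big\rangle
\le-\mathfrak h_{v+w}(u_t).
\end{equation}

Let $u^1,\dots,u^k$ be orthonormal, and let $\mathcal G(t)$ be the Gram determinant of
$u^1_t,\dots,u^k_t$. It is continuous, $\mathcal G(0)=1$, and $\mathcal G(t)>0$ because
$V_t$ is injective. A time-independent change of basis in the span of the $u^i$ does
not alter $\mathcal G'/\mathcal G$. At a given $t>0$ we may therefore assume that the
$u^i_t$ are orthonormal. Then \eqref{e:diss} and the min--max principle give
\[
\frac{\mathcal G'(t)}{\mathcal G(t)}
=2\sum_{i\le k}\re\langle u^i_t,\dot u^i_t\rangle
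\le-2\sum_{i\le k}\epsilon_i .
\]
Integrate over $(0,\beta)$ and maximize over the orthonormal family. The singular
values $s_1\ge s_2\ge\dots$ of the compact operator $V_\beta$ thus satisfy
\[
\prod_{i\le k}s_i\le\prod_{i\le k}e^{-\beta\epsilon_i}\qquad\text{for all }k .
\]
For non-increasing positive sequences, such inequalities between partial products
imply the same inequalities between partial sums \cite[Section II.3]{Bh}. Hence
$\|V_\beta\|_1\le\sum_ie^{-\beta\epsilon_i}$. Summing over the sectors completes the
proof.
\end{proof}

\end{document}
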